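\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{claim}{Claim}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{itemsep=0pt,topsep=2pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\inn}{\mathsf{i}}
\newcommand{\out}{\mathsf{o}}

\title{Positive braid closures and $\R$-covered foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
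Let $L=L_1\cup\dots\cup L_n$ be a non-split positive braid closure in $S^3$, other than the unknot or a connected sum of Hopf links. We show that every rational surgery on $L$ with slopes $s_k<2g(L_k)-1$ admits a co-oriented $\R$-covered taut foliation, and therefore has left-orderable fundamental group. In particular, the L-space conjecture holds for all surgeries on $(1,1)$ L-space knots.
\end{abstract}
\maketitle

\section{Introduction}
According to the L-space conjecture \cite{BGW,Juh}, three properties of an irreducible rational homology $3$-sphere $Y$ should agree:
\begin{enumerate}[label=(\alph*)]
\item $Y$ is not an L-space;
\item the group $\pi_1(Y)$ is left-orderable;
\item there is a co-oriented taut foliation on $Y$.
\end{enumerate}
Property (c) implies (a) \cite{OS04,Bow,KR}. It is known to imply (b) when the foliation is \emph{$\R$-covered}, that is, when the leaf space of its lift to the universal cover is a line \cite{BRW}.

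If $K\subset S^3$ is a nontrivial positive L-space knot, then $S^3_r(K)$ satisfies (a) exactly when $r<2g(K)-1$ \cite{KMOS,RR}. The known examples are mostly positive braid closures; in the SnapPy census this is true of all $632$ but one \cite{BK}. Following work of Krishna \cite{Kri20,Kri25}, Nie \cite{Nie26} established (c) throughout this range for all nontrivial positive braid knots. His theorem covers every non-split positive braid closure having a knotted component, with slopes $s_k<2g(L_k)-1$.

Much less is known about (b). Representations into $\widetilde{\mathrm{SL}}_2(\R)$ give part of the range for some knots \cite{CD,Var}. Zung \cite{Zung} and Zhao \cite{Zhao} treat fillings of pseudo-Anosov mapping tori whose invariant foliations are co-orientable. Zhao does so by constructing $\R$-covered foliations, and he obtains the whole range for the $(-2,3,2q+1)$-pretzel knots.

In this paper, we obtain the whole range for all positive braids.

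\begin{maintheorem}
Let $L\subset S^3$ be a non-split positive braid closure with components $L_1,\dots,L_n$, and suppose that $L$ is neither the unknot nor a connected sum of Hopf links. Let $M$ be the result of surgery on $L$ with slopes $s_k\in\Q$, where $s_k<2g(L_k)-1$ for every $k$. Then $M$ admits a co-oriented $\R$-covered taut foliation, and $\pi_1(M)$ is left-orderable.
\end{maintheorem}

This strengthens the conclusion of Nie's theorem and weakens its hypothesis. No further link can be allowed. On each excluded link, surgery with all slopes equal to a large negative integer bounds a negative definite plumbing tree without bad vertices, and so is an L-space \cite[Lemma~2.6]{OS03}.

The bound on the slopes is sharp for L-space knots. For the other positive braid knots it is sharp in the following sense.

\begin{theorem}\label{sharp}
Let $K$ be a nontrivial positive braid knot and let $r\in\Q$. The group $\pi_1(S^3_r(K))$ has an orientation-preserving action on $\R$ in which the dual knot has no fixed point if and only if $r<2g(K)-1$.
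\end{theorem}

The new part of Theorem~\ref{sharp} is the existence of the action. The converse follows from the conjugate-slope property at $2g(K)-1$, which Clay, Lu and Staruch \cite[Section~3]{CLS} prove for a large class of positive braids. They report that Nie has an unpublished proof for all positive braid knots. We include a short direct proof of the converse.

Together with a theorem of Li \cite{Li24}, the Main Theorem has the following consequence.

\begin{corollary}\label{conjecture}
Let $K$ be an L-space knot which is a positive braid closure. For irreducible rational homology spheres obtained by surgery on $K$, we have
\[
(a)\Leftrightarrow(c)\quad\text{and}\quad(a)\Rightarrow(b).
\]
If $K$ also has tunnel number one, then $(a)$, $(b)$ and $(c)$ are equivalent for these manifolds. In particular, the L-space conjecture holds for all surgeries on $(1,1)$ L-space knots in $S^3$.
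\end{corollary}

For $(1,1)$ L-space knots, $(a)\Rightarrow(b)$ is the implication left open in \cite{Nie26}. We now have it for $631$ of the census L-space knots. One of them is $o9\_19364$, for which the slopes in $(24,27)$ are listed as open in \cite{Zhao}.

We do not prove $(b)\Rightarrow(a)$ for every positive braid L-space knot. By Theorem~\ref{sharp}, what remains is to exclude actions in which the dual knot has a fixed point. Our method also says nothing about L-space knots that are not positive braid closures.

The foliations in \cite{Kri20,Kri25,Nie26} come from Li's theory of laminar branched surfaces \cite{Li02}. We build ours directly on the Wirtinger complex, in the spirit of \cite{Cal00}. The input is one homeomorphism of intervals for each crossing, subject to a single equation, and we solve this equation one row of the braid at a time. Positivity of the braid then prevents the leaf space from branching. Two ideas are taken from \cite{Nie26}. Our cell structure is dual to a variant of Nie's pinched branched surface. Our marked crossings, together with the way they are counted, are modeled on his Type~X crossings.

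Section~\ref{sec:foliation} constructs a foliation from a solution of the equation, and Section~\ref{sec:leaf} shows that it is $\R$-covered. Section~\ref{sec:maps} solves the equation. Section~\ref{sec:slopes} determines the slopes that arise. The results above are deduced in Section~\ref{sec:conclusion}.

\section{Foliation construction}\label{sec:foliation}
Let $L$ be the closure of a positive braid word on $m\ge2$ strands in which every generator occurs, and let $X=S^3\setminus\operatorname{int}\nu(L)$. Our foliations are topological, and we call one \emph{taut} if a closed transversal meets every leaf. Such a foliation can be isotoped to have smooth leaves and to be taut in the usual sense \cite{Cal01,CKR}.

\subsection{The braid diagram}
Draw the closed braid on a sphere $\Sigma$, with the strands running from left to right. The $m$ positions of the strands are called \emph{levels} and are numbered from the bottom. A crossing $\sigma_i$ lies in \emph{row} $i$, between levels $i$ and $i+1$. An \emph{edge} is an arc of the diagram between consecutive crossings. The complementary regions are the bottom region, the top region, and the \emph{bricks}. A brick lies between two consecutive crossings of a row.

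At a crossing $c$ in row $i$ we use the labels of Figure~\ref{fig:crossing}. The under-strand enters as the edge $U$ on level $i$ and leaves as $U'$ on level $i+1$. The over-strand enters as $O$ on level $i+1$ and leaves as $O'$ on level $i$. The regions below, to the left, to the right and above are $S$, $W$, $E$ and $N$.

\begin{figure}[!htbp]
\centering
\begin{tikzpicture}[scale=0.95]
\draw[thick,->] (-1.5,1.5)--(1.5,-1.5);
\draw[thick] (-1.5,-1.5)--(-0.15,-0.15);
\draw[thick,->] (0.15,0.15)--(1.5,1.5);
\draw[dashed] (0,-1.4)--(-1.4,0)--(0,1.4)--(1.4,0)--cycle;
\fill (0,-1.4) circle (1.6pt) node[below] {$S$};
\fill (0,1.4) circle (1.6pt) node[above] {$N$};
\fill (-1.4,0) circle (1.6pt) node[left] {$W$};
\fill (1.4,0) circle (1.6pt) node[right] {$E$};
\node[left] at (-1.5,1.5) {$O$};
\node[left] at (-1.5,-1.5) {$U$};
\node[right] at (1.5,1.5) {$U'$};
\node[right] at (1.5,-1.5) {$O'$};
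\end{tikzpicture}
\caption{A crossing $c$ and its dual square $Q_c$.}
\label{fig:crossing}
\end{figure}

Rotating the diagram through a half turn and reversing its orientation gives another positive braid diagram. This \emph{half-turn symmetry} exchanges $U$ with $U'$, $O$ with $O'$, $S$ with $N$, and $W$ with $E$.

Let $m_k$ be the number of strands of $L_k$, and let $w_k$ be its number of self-crossings. Since $L_k$ is itself a positive braid closure, we have \cite{Sta}
\begin{equation}\label{genus}
2g(L_k)-1=w_k-m_k.
\end{equation}

\subsection{The Wirtinger complex}
Push $L$ slightly in front of $\Sigma$, and let $B$ be the ball behind $\Sigma$. Give $\partial B$ the cell structure dual to the diagram. It has a vertex for each region, an edge for each edge, and a square $Q_c$ for each crossing. We keep the same names for dual cells, and we orient the dual edges upward.

Join all vertices by rays to a point $o$ in front of $\Sigma$, and collapse the rays to $o$. At each crossing, the loops $O$ and $O'$ then cobound a bigon passing between the two strands. Collapse each of these bigons to an arc. The image of $B$ is the Wirtinger complex $\W\subset X$. Thus $\W$ is obtained from $B$ by identifying all vertices, and identifying $O$ with $O'$ at every crossing.

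The rest of $X$ is a collar of $\partial X$, attached to the front sides of the squares. The square $Q_c$, with $O$ glued to $O'$, is an annulus around the under-strand, bounded by the positive meridians $U$ and $U'$. The torus $\partial\nu(L_k)$ is the union of these annuli, placed end to end, over all crossings whose under-strand lies in $L_k$. Their sides $O'$ join up to form the blackboard longitude $\lambda_k+w_k\mu_k$, oriented along $L_k$.

\subsection{Crossing maps}
For each crossing $c$, choose a \emph{weight} $\ell_c>0$ and an increasing homeomorphism $f_c\colon[0,1]\to[0,\ell_c]$. Define homeomorphisms $\inn_c,\out_c\colon[0,2]\to[0,1+\ell_c]$ by
\[
\inn_c(y)=\begin{cases}y,&y\le1,\\ 1+f_c(y-1),&y\ge1,\end{cases}
\qquad
\out_c(y)=\begin{cases}f_c(y),&y\le1,\\ \ell_c+y-1,&y\ge1.\end{cases}
\]
If $c$ lies in row $i$, let $\phi_c$ be the homeomorphism of $\R$ which is the identity outside $[i-1,i+1]$ and is given there by $\out_c^{-1}\circ\inn_c$, after translating this interval to $[0,2]$.

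\begin{definition}
The family $(f_c)$ is \emph{closed} if the composition of the maps $\phi_c$, applied in the order of the braid word, is the identity. We write $\ell(L_k)$ for the total weight of the crossings whose under-strand lies in $L_k$.
\end{definition}

\begin{theorem}\label{foliation}
A closed family determines a co-oriented foliation $\F$ of $X$ which is positively transverse to the edges of $\W$. Its restriction to $\partial\nu(L_k)$ is linear of slope $w_k-\ell(L_k)$. If these slopes are rational, then $\F$ extends to a co-oriented taut foliation of the filled manifold.
\end{theorem}
\begin{proof}
Parametrize each edge of $\W$ by $[0,1]$. Regard $Q_c$ as a bigon from $S$ to $N$, whose sides are the paths $UO$ and $O'U'$, each parametrized by $[0,2]$. Choose a function $u_c\colon Q_c\to[0,1+\ell_c]$ which restricts to $\inn_c$ on the first side and to $\out_c$ on the second, and whose level sets form a product family of arcs joining the two sides.

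A vertical line in the diagram, away from the crossings, gives a path of $m$ dual edges parametrized by $[0,m]$. When the line moves across $c$, the level arcs of $u_c$ carry the parameter $y$ to $\phi_c(y)$. Since the family is closed, the level arcs join up into circles, one for each point of $(0,m)$. Fill these circles with parallel disks in $B$, shrinking to the bottom and top vertices.

We have $u_c|_O=u_c|_{O'}+1$, and $u_c$ agrees with the parameter on $U$ and on $U'$ up to a constant. So the functions $u_c$ define a transverse invariant measure of full support on $\partial\nu(L_k)$. Its period is $1$ on $\mu_k$ and $\ell(L_k)$ on $\lambda_k+w_k\mu_k$. Hence the level arcs form a linear foliation of slope $w_k-\ell(L_k)$. Extend it over the collar as a product.

Near an interior point of a square or of an edge, we have glued product foliations along transverse faces, so we have a foliation chart. It remains to examine $o$.

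The link of $o$ is a sphere, tiled by corners of $B$ and corners of the collar. The leaf through $o$ divides it into a positive part, a negative part and a zero set. The corner of $B$ at the bottom vertex is positive, and the corner at the top vertex is negative. At a brick, and at each vertex of $\partial X$, the outgoing edges are consecutive. There the zero set is a single arc, which cuts the corner into a positive disk and a negative disk. It follows that the zero set is a closed $1$-manifold, and that each component of the positive part contains the initial end of an edge.

The corner of $Q_c$ at $S$ joins the initial ends of $U$ and $O'$ within the positive part, and $O=O'$ in $\W$. So every edge is joined to the edge $O'$ of the crossing at which it ends. Repeating this step, we descend to level $1$ and then run through all edges of that level. Hence the positive part is connected. By the half-turn symmetry, so is the negative part. The zero set is therefore a single circle, and both parts are disks. Thus the leaf through $o$ is locally a disk, the nearby leaves on either side are parallel disks, and we have a chart at $o$.

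If the slopes are rational, cap off the boundary circles by meridian disks of the filling tori. A path of $m$ dual edges from the bottom vertex to the top vertex is a transverse loop at $o$. It meets every leaf, since every leaf meets $B$.
\end{proof}

\section{The leaf space}\label{sec:leaf}
Fix a closed family with rational slopes. Let $M$ be the filled manifold, and let $\Lambda$ be the leaf space of the lifted foliation on its universal cover. By Novikov's theorem, which holds for topological foliations \cite{Sol}, $\Lambda$ is an oriented simply connected $1$-manifold, possibly non-Hausdorff, and every transversal embeds in it.

\subsection{Lines in the leaf space}\label{sec:lines}
Fix a lift of $B$, and use the same names for its cells. The leaves meeting it form a closed interval $I\subset\Lambda$. Let $p_R\in I$ be the leaf through the vertex $R$, and let $J_e=[a_e,b_e]\subset I$ be the image of the edge $e$. Let $x_e\in\pi_1(M)$ be the deck transformation taking the initial vertex of $e$ to its terminal vertex. The $x_e$ generate $\pi_1(M)$, because the Wirtinger generators are words in them.

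Let $z$ be the deck transformation taking the bottom vertex to the top vertex. If $e_1,\dots,e_m$ are the edges on a vertical line, listed upward, then $z=x_{e_m}\cdots x_{e_1}$. The sets
\[
\Lambda_e=\bigcup_{j\in\mathbb Z}x_e^jJ_e,\qquad \Lambda_z=\bigcup_{j\in\mathbb Z}z^jI
\]
are images of transverse lines. So they are open subsets of $\Lambda$ homeomorphic to $\R$. The element $x_e$ moves every point of $\Lambda_e$ upward, and $z$ does the same on $\Lambda_z$.

At a crossing $c$, put $x=x_U$. The edges $O'$ and $O$ are lifts of one edge of $\W$, starting at $S$ and $W$. Hence $xO'=O$, which gives $x_{U'}=x$ and $x_O=xx_{O'}x^{-1}$. The translates $x^jQ_c$ form a strip, in which every leaf runs from one boundary line to the other. Therefore
\begin{equation}\label{lines}
\Lambda_U=\Lambda_{U'}\supset[p_S,p_N],\qquad \Lambda_O=x\Lambda_{O'}.
\end{equation}

\subsection{The lines coincide}
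\begin{theorem}\label{covered}
We have $\Lambda=\Lambda_z=\Lambda_e$ for every edge $e$. In particular, the foliation of $M$ is $\R$-covered, and the cores of the filling tori act on $\Lambda$ without fixed points.
\end{theorem}
\begin{proof}
Identify $\Lambda_z$ with $\R$. Intervals are taken in $\Lambda_z$ unless stated otherwise. Let $T\in\R\cup\{+\infty\}$ be maximal such that $[a_e,T)\subset\Lambda_e$ for every $e$ with $a_e<T$. Call these edges \emph{active}. An active edge $e$ is \emph{bounded} if $[a_e,T)$ has a supremum $T_e$ in $\Lambda_e$, and \emph{unbounded} otherwise. Each $\Lambda_e$ is open and contains $a_e$. So maximality gives the following fact:
\begin{equation}\label{maximal}
\text{if $T$ is finite, then $T\notin\Lambda_e$ for some active edge $e$.}
\end{equation}

Let $e^+$ denote the edge $U'$ of the crossing at which $e$ ends. Since every row contains a crossing, the sequence $e,e^+,e^{++},\dots$ climbs to level $m$ and then cycles through all edges of that level.

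\begin{claim}\label{transfer}
Suppose that $p_N<T$ at a crossing. If $U'$ is bounded, then so are $U$ and $O$, and $T_U=T_O=T_{U'}$. If $O$ is unbounded, then all four edges at the crossing are unbounded.
\end{claim}
\begin{proof}
All four edges are active. By \eqref{lines}, $U$ and $U'$ are bounded together, with the same supremum. Suppose that they are bounded. In $\Lambda_U$ we have $p_E=x^{-1}p_N<x^{-1}T_U<T_U$, so $x^{-1}T_U\in[p_S,T)$. Hence $[p_S,x^{-1}T_U]\subset\Lambda_{O'}$. Applying $x$, we see that $\Lambda_O$ contains the segment of $\Lambda_U$ from $p_W$ to $T_U$. Thus $O$ is bounded and $T_O=T_U$.

If $O$ is unbounded, it follows that $U$ and $U'$ are unbounded. Then $x$ maps $[p_S,T)$ onto $[p_W,T)$, which is a terminal ray of $\Lambda_O$. So $[p_S,T)$ is a terminal ray of $x^{-1}\Lambda_O=\Lambda_{O'}$.
\end{proof}

\begin{claim}\label{above}
$T>\max I$.
\end{claim}
\begin{proof}
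Suppose not. Let $e$ be active, and consider the crossing at which it ends. If $p_N\ge T$, then $T\in[a_e,p_N]\subset\Lambda_e$. If $p_N<T$, then $e^+$ is active, and $T\in\Lambda_{e^+}$ implies $T\in\Lambda_e$ by Claim~\ref{transfer}. The sequence $e,e^+,\dots$ eventually reaches the top row, where $p_N=\max I\ge T$. So $T\in\Lambda_e$ for every active $e$, contrary to \eqref{maximal}.
\end{proof}

\begin{claim}\label{unbounded}
Every edge is unbounded.
\end{claim}
\begin{proof}
By Claim~\ref{above}, all edges are active and Claim~\ref{transfer} applies at every crossing. Suppose that some edge on level $m$ is bounded. Then every edge is bounded, with the same supremum $T^*$. Take the edges $e_1,\dots,e_m$ on a vertical line, and set $y_m=T^*$ and $y_{i-1}=x_{e_i}^{-1}y_i$. If $b_{e_i}<y_i\le T^*$ in $\Lambda_{e_i}$, then $y_{i-1}\in(a_{e_i},T)$. Since $a_{e_i}=b_{e_{i-1}}$, downward induction gives $z^{-1}T^*=y_0\in\Lambda_z$. Hence $T^*\in\Lambda_z$. As $T^*$ is an upper limit point of $[a_e,T)$ and $\Lambda_z$ is a line, $T$ is finite and equal to $T^*$. This contradicts \eqref{maximal}.

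So all edges on level $m$ are unbounded. Suppose that the same holds on level $i+1$. By Claim~\ref{transfer}, the edge $O'$ of each crossing in row $i$ is unbounded. Every other edge on level $i$ is the edge $U'$ of a crossing in row $i-1$, whose edge $O$ is the preceding edge on level $i$. Applying Claim~\ref{transfer} along the level, we find that all its edges are unbounded.
\end{proof}

By Claim~\ref{unbounded}, each $x_e$ maps $[a_e,T)$ onto $[b_e,T)$. Hence $z$ maps $[\min I,T)$ onto $[\max I,T)$. Since $z$ has no fixed point in $\Lambda_z$, we get $T=+\infty$. Thus $\Lambda_e$ and $\Lambda_z$ agree above $a_e$. By the half-turn symmetry they also agree below $b_e$, so they are equal.

Now every generator $x_e$ preserves $\Lambda_z$, and the translates of $I$ cover $\Lambda$. Therefore $\Lambda=\Lambda_z$. Each $x_e$ is a meridian, hence a power of a conjugate of the corresponding core. So the cores have no fixed points.
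\end{proof}

\section{Crossing maps for the foliation}\label{sec:maps}
From now on, $L$ satisfies the hypothesis of the Main Theorem. In this section we construct closed families with prescribed weights.

\subsection{Choice of the diagram}
A crossing lies \emph{along} a brick if it occurs between the two ends of the brick in the cyclic braid word. Rows $0$ and $m$ are considered empty.

\begin{lemma}\label{diagram}
The link $L$ has a positive braid diagram with a brick $R$, in some row $t$, such that:
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} each of the rows $1,\dots,m-1$ has at least two crossings, and row $t$ has at least three;
\item\label{D2} no crossing of row $t-1$ lies along $R$;
\item\label{D3} either none or all of the crossings of row $t+1$ lie along $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a positive word for $L$ on as few strands as possible. Among the words obtained from it by braid relations and cyclic permutations, choose one with the largest sum of indices. Every generator occurs, since $L$ is non-split. If a generator occurred just once, then $L$ would be the closure of a positive braid on fewer strands \cite[Lemma~4.1]{Nie26}. So every row has at least two crossings.

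Call rows $i$ and $i+1$ \emph{interleaved} if $\sigma_i,\sigma_{i+1},\sigma_i,\sigma_{i+1}$ is a subsequence of the cyclic word. If they are not interleaved, then all crossings of either row lie along one brick of the other. In that case the diagram is a connected sum of its part in rows $\le i$ and its part in rows $>i$. Divide the rows into maximal blocks in which consecutive rows are interleaved. Since $L$ is not a connected sum of Hopf links, some block is not a single row with two crossings. Fix such a block.

The lowest row of the block has a brick satisfying \ref{D2}. Let $t$ be the highest row of the block having such a brick, and call the brick $R$. If $t$ is the top row of the block, then \ref{D3} holds. Otherwise, at most one crossing of row $t+1$ lies along $R$, because two consecutive ones would bound a brick satisfying \ref{D2} in row $t+1$. If there were exactly one, commutations would produce the subword $\sigma_t\sigma_{t+1}\sigma_t$, and the braid relation would increase the sum of indices. So there is none, and \ref{D3} holds again.

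Finally, if row $t$ had only two crossings, then by \ref{D2} and \ref{D3} it would be interleaved with neither neighbor. This contradicts the choice of the block.
\end{proof}

\subsection{Marked crossings}
Fix a diagram as in Lemma~\ref{diagram}. Let $v$ and $\alpha$ be the left and right ends of $R$, and let $\beta$ be the next crossing of row $t$ after $\alpha$. These three crossings are distinct. Put $\alpha_t=\alpha$ and $\beta_t=\beta$, and continue as follows:
\begin{enumerate}
\item for $t<i\le m-1$, let $\alpha_i$ be the last crossing of row $i$ before $\alpha_{i-1}$;
\item for $1\le i<t$, let $\beta_i$ be the first crossing of row $i$ after $\beta_{i+1}$.
\end{enumerate}
We call these $m$ crossings \emph{marked}, and all other crossings \emph{ordinary}. Every row contains an ordinary crossing. Weights are \emph{admissible} if $\ell_c>1$ at marked crossings and $0<\ell_c<1$ at ordinary ones.

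\begin{theorem}\label{closed}
Let $\Omega$ be a compact set of admissible weights for the crossings other than $v$. There is $\varepsilon_0>0$ such that every element of $\Omega$, together with any $\ell_v\in(0,\varepsilon_0)$, is the system of weights of a closed family.
\end{theorem}

The proof occupies the next two subsections. At every ordinary crossing we take $f_c(y)=\ell_cy$. If such a crossing lies in row $i$, then
\begin{equation}\label{up}
\phi_c(i)=i+1-\ell_c>i.
\end{equation}
Crossings in other rows fix the point $i$. We follow a point of $\R$ around the braid by applying the maps $\phi_c$ in order, and say that it \emph{returns} if it is fixed by one full turn.

\subsection{The outer rows}
\begin{lemma}\label{outer}
The maps $f_c$ at the marked crossings outside row $t$ can be chosen so that the following hold, whatever the weights and maps in row $t$ may be.
\begin{enumerate}[label=\textup{(\roman*)}]
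\item Every point $y\ge t+1$, started at $\alpha$, stays $\ge t+1$ and returns.
\item Every point $y\le t-1$, started at $\beta$, stays $\le t-1$ and returns.
\end{enumerate}
The chosen maps are bi-Lipschitz, with constants depending only on $\Omega$.
\end{lemma}
\begin{proof}
We arrange the following statement by downward induction on $i\ge t$, using only the maps in rows above $i$: every point $y\ge i+1$, started at $\alpha_i$, stays $\ge i+1$ and returns. It is trivial for $i=m-1$, and it is (i) for $i=t$.

Suppose that it holds for some $i>t$. Let $H$ be the composition of the maps $\phi_c$ from just after $\alpha_i$ to just before $\alpha_i$. By \eqref{up}, points $\ge i$ stay $\ge i$ along the way. They are therefore unaffected by the rows below $i$, so $H$ is already defined on them. We have $H(i+1)=i+1$ by induction, and $H(i)=i+q$ with $0<q<1$ by \eqref{up}. Define $f=f_{\alpha_i}$ on $[q,1]$ by
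\[
f\bigl(H(i+y)-i\bigr)=\ell_{\alpha_i}-1+y,\qquad y\in[0,1],
\]
and let $f$ be linear on $[0,q]$. Then $\phi_{\alpha_i}H(i+y)=i+y$. Thus every point $\ge i$, started just after $\alpha_i$, stays $\ge i$ and returns. No crossing of row $i$ lies between $\alpha_i$ and $\alpha_{i-1}$, so the statement holds for $i-1$.

A bi-Lipschitz constant for $f_c$ gives one for $\phi_c$. By induction, $H$ is uniformly bi-Lipschitz on $[i,m]$. Together with \eqref{up}, this bounds $q$ away from $0$. Hence $f$ is uniformly bi-Lipschitz as well.

Statement (ii) follows by the half-turn symmetry. This reverses the word, reflects $[0,m]$, and replaces $f_c(y)$ by $\ell_c-f_c(1-y)$.
\end{proof}

\subsection{The middle row}
It remains to choose $f_\alpha$ and $f_\beta$. Translate $\R$ so that row $t$ acts on $[0,2]$. Let $H_0$, $H_1$ and $H_2$ be the compositions of the maps $\phi_c$ strictly between $\alpha$ and $\beta$, between $\beta$ and $v$, and between $v$ and $\alpha$, respectively. They have a common bi-Lipschitz constant $C\ge1$ depending only on $\Omega$. We take $\varepsilon_0=C^{-3}$ and put $H=H_2\phi_vH_1$.

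We have $H_0(1)=1$, and Lemma~\ref{outer} gives
\begin{equation}\label{ends}
H_0(2)\ge2,\quad HH_0(2)=2,\quad H(0)\le0,\quad H_0H(0)=0.
\end{equation}
In particular, $H(2)\le2$ and $H_0(0)\ge0$. Moreover,
\begin{equation}\label{clean}
H_2|_{[0,1]}=\mathrm{id},\qquad H_1([1,2])\subset[1,2].
\end{equation}
Indeed, the first statement follows from \ref{D2}, and $H_1(1)\ge1$ follows from \eqref{up}. By \ref{D3}, one of $H_1$ and $H_2$ fixes $2$. If it is $H_2$, then $H(2)\le2$ gives $H_1(2)\le2$.

\begin{proof}[Proof of Theorem~\ref{closed}]
By \eqref{up} and \eqref{clean}, $H(1)>1$. Choose $p\in(0,1)$ with $H(p)>1$, and put $q=H(p)-1\in(0,1)$. Write $d_\alpha=\ell_\alpha-1$ and $d_\beta=\ell_\beta-1$. We require $f_\alpha(q)=d_\alpha$ and $f_\beta(p)=1$, and we call
\[
f_\alpha\colon[0,q]\to[0,d_\alpha],\qquad f_\beta\colon[p,1]\to[1,1+d_\beta]
\]
the \emph{free parts}. The remaining parts are encoded by the homeomorphisms
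\[
a\colon[0,1]\to[q,1],\quad a(y)=f_\alpha^{-1}(d_\alpha+y),\qquad
b\colon[0,1]\to[0,p],\quad b(y)=f_\beta^{-1}(y).
\]
For $y\in[0,1]$ we have $\phi_\alpha(1+a(y))=1+y$ and $\phi_\beta(y)=b(y)$.

By Lemma~\ref{outer} and $H_0(1)=1$, the family is closed if the points of $[1,2]$ just after $\alpha$ return, and the points of $[0,1]$ just before $\beta$ return. That is, for $y\in[0,1]$ we need
\begin{equation}\label{return}
1+a(y)=H\phi_\beta H_0(1+y),\qquad b(y)=H^{-1}\phi_\alpha^{-1}H_0^{-1}(y).
\end{equation}
Define four maps on $[0,1]$:
\begin{align*}
h_+(y)&=H_0^{-1}(1+y)-1, & G_+(y)&=H\out_\beta^{-1}(1+y)-1,\\
h_-(y)&=H_0(y), & G_-(y)&=H^{-1}\inn_\alpha^{-1}(d_\alpha+y).
\end{align*}
The maps $h_\pm$ embed $[0,1]$ in itself, with $h_+(0)=0$ and $h_-(1)=1$. The maps $G_\pm$ involve only the free parts, and $G_+(0)=q$, $G_-(1)=p$.

For $y\ge h_+(p)$, the right side of the first equation in \eqref{return} involves only the free part of $f_\beta$. For $y\le h_-(q)$, the right side of the second involves only the free part of $f_\alpha$. By \eqref{ends}, the equations on these intervals say that $a$ and $b$ extend given homeomorphisms
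\[
a_0\colon[h_+(p),1]\to[G_+(1),1],\qquad b_0\colon[0,h_-(q)]\to[0,G_-(0)].
\]
On the remaining intervals, substitute $h_+b(y)$ for $y$ in the first equation and $h_-a(y)$ for $y$ in the second. They become
\begin{equation}\label{system}
a\circ h_+\circ b=G_+,\qquad b\circ h_-\circ a=G_-.
\end{equation}
Consider the increasing embeddings
\[
\Phi=h_+\circ G_-\colon[0,1]\to(0,1),\qquad \Psi=G_+\circ h_-\colon[q,1]\to(q,1).
\]

\begin{claim}\label{fixed}
The free parts can be chosen so that each of $\Phi$ and $\Psi$ has exactly one fixed point.
\end{claim}
\begin{proof}
For $y\in[0,1]$ we have $\phi_v^{-1}(y)=\ell_vy$ and $\phi_v(1+y)=2-\ell_v+\ell_vy$. So \eqref{clean} gives
\begin{align*}
\Phi(y)&=h_+H_1^{-1}\bigl(\ell_v(d_\alpha+y)\bigr) &&\text{if } y\le1-d_\alpha,\\
\Psi(y)&=H_2\bigl(2-2\ell_v+\ell_vH_1(1+h_-(y)-d_\beta)\bigr)-1 &&\text{if } h_-(y)\ge d_\beta.
\end{align*}
On these intervals the Lipschitz constants are at most $C^3\ell_v<1$. On the complementary intervals,
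\[
\Phi(y)=h_+H^{-1}\bigl(1+f_\alpha^{-1}(d_\alpha+y-1)\bigr),\qquad
\Psi(y)=Hf_\beta^{-1}\bigl(1+h_-(y)\bigr)-1.
\]
Here only the free parts occur, and they are arbitrary. Choose them so that these two expressions are affine in $y$.

Now $\Phi(y)-y$ is positive at the left end of its domain and negative at the right end. It is strictly decreasing on one subinterval and affine on the complementary one, either of which may be empty. Hence it has exactly one zero. The same argument applies to $\Psi$.
\end{proof}

Define $a=G_+b_0^{-1}h_+^{-1}$ on $[0,\Phi(0)]$, and $a=a_0$ on $[\Phi(1),1]$. This maps the two intervals onto $[q,\Psi(q)]$ and $[\Psi(1),1]$, respectively. By Claim~\ref{fixed}, the forward images under $\Phi$ of the first two intervals tile the complement of its fixed point. The same holds for $\Psi$ and the last two intervals. So $a$ extends to a homeomorphism $[0,1]\to[q,1]$ with $a\Phi=\Psi a$.

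Define $b=b_0$ on $[0,h_-(q)]$, and $b=G_-a^{-1}h_-^{-1}$ on $[h_-(q),1]$. This is a homeomorphism onto $[0,p]$, and the second equation of \eqref{system} holds. The first equation holds on $[0,h_-(q)]$ by the definition of $a$. On $[h_-(q),1]$ we have
\[
ah_+b=a\Phi a^{-1}h_-^{-1}=\Psi h_-^{-1}=G_+.
\]
Thus \eqref{return} holds, and the family is closed.
\end{proof}

\section{Slopes realized by closed families}\label{sec:slopes}

\subsection{Slope realization}
The following count is the one used in \cite[Section~5]{Nie26}.

\begin{lemma}\label{count}
Exactly $m_k$ marked crossings have their under-strand in $L_k$.
\end{lemma}
\begin{proof}
By the choice of the marked crossings, we have the following equalities of regions:
\[
N(\alpha_i)=E(\alpha_{i+1}),\qquad S(\beta_i)=W(\beta_{i-1}),\qquad E(\alpha_t)=W(\beta_t).
\]
Hence the dual edges
\[
U(\beta_1),\dots,U(\beta_t),\ U'(\alpha_t),\dots,U'(\alpha_{m-1})
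\]
form an upward path from the bottom region to the top region. This path crosses the under-strand of each marked crossing once. It crosses $L_k$ exactly $m_k$ times, since $L_k$ winds $m_k$ times around the braid axis.
\end{proof}

\begin{theorem}\label{realize}
If $s_k<2g(L_k)-1$ for every $k$, then there is a closed family with $w_k-\ell(L_k)=s_k$ for every $k$.
\end{theorem}
\begin{proof}
By \eqref{genus}, $w_k-s_k>m_k$. Give $v$ a weight $\varepsilon\in[0,\eta]$, and give all other ordinary crossings the weight $\eta$. For each $k$, divide what remains of $w_k-s_k$ equally among the $m_k$ marked crossings of Lemma~\ref{count}. If $\eta>0$ is small, these marked weights exceed $1$ for all $\varepsilon\in[0,\eta]$. As $\varepsilon$ varies, the weights away from $v$ form a compact admissible set $\Omega$. Apply Theorem~\ref{closed} with $0<\varepsilon<\min(\eta,\varepsilon_0)$.
\end{proof}

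\subsection{The upper bound for knots}
\begin{theorem}\label{upper}
Let $K$ be a nontrivial positive braid knot and let $r\in\Q$. If $\pi_1(S^3_r(K))$ acts on $\R$ preserving orientation, and the dual knot has no fixed point, then $r<2g(K)-1$.
\end{theorem}
\begin{proof}
Take a diagram as in Lemma~\ref{diagram}, with $m$ strands and $w>m$ crossings. Map the lifts of $o$ equivariantly to $\R$, and define $p_R$, $J_e=[a_e,b_e]$ and $x_e$ as in Subsection~\ref{sec:lines}. The meridian is a nonzero power of the dual knot, so we may assume that every $x_e$ moves every point upward.

The peripheral subgroup acts through the cyclic group generated by the dual knot. In a suitable coordinate, $\mu$ and $\lambda$ therefore act as translations by $1$ and $-r$. Transport this coordinate equivariantly to all lifts of the boundary torus. Let $u_e$ be the coordinate of the lift which the edge $e$ encircles, normalized by $u_e(a_e)=0$. At a crossing $c$, with $x=x_U$, we have
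\[
u_{O'}=u_O\circ x,\qquad u_{U'}=u_U-\ell_c,\qquad\text{where }\ell_c:=u_U(p_E)>0.
\]
The sum of the $\ell_c$ is the translation length $w-r$ of the blackboard longitude. Suppose that $r\ge2g(K)-1$, so that this sum is at most $m$.

Since $w>m$, fewer than $m$ crossings have $\ell_c\ge1$. Now $p_E-p_W$ has the sign of $\ell_c-1$, and these differences add up to zero along each row. So each row has exactly one \emph{long} crossing, with $\ell_c>1$. Its other crossings, of which there is at least one, are \emph{short}, with $\ell_c<1$.

We choose points $y(e)\in J_e$ by following the knot once, from the edge $O'$ of a short crossing to the edge $O$ of the same crossing. Start with $y(e)=b_e$. When passing over, put $y(O')=x^{-1}y(O)$. When passing under, put $y(U')=x^{j}y(U)$, where $j=j_c\ge0$ is least such that $y(U')\ge p_E$. The coordinate $u_e(y(e))$ starts at $1$ and is unchanged when passing over. When passing under, it changes by $j_c-\ell_c$ and becomes less than $1$. Hence $\sum j_c<\sum\ell_c\le m$. Long crossings have $j_c\ge1$. So $j_c=1$ at the $m-1$ long crossings, and $j_c=0$ at the short ones.

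At every short crossing, including the initial one, we now have
\begin{equation}\label{short}
y(O')\le p_E\le y(U')=y(U)\le p_W\le y(O).
\end{equation}
So $y$ does not increase there along either level. At a long crossing, $y(O)=xy(O')$ and $y(U')=xy(U)$.

Since $y$ is periodic along level $1$, we must have $y(O')\ge y(U)$ at the long crossing of row $1$. This gives $y(U')\le y(O)$, so $y$ does not increase along level $2$ at any crossing of row $1$. Repeating the argument row by row, we find that $y$ never increases along level $m$, and is therefore constant there. Then $y(O')=y(U)$ at the long crossing of row $m-1$, so $y$ is also constant along level $m-1$. At a short crossing of row $m-1$, \eqref{short} now gives $p_E=p_W$. This contradicts $\ell_c<1$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
We use two results on left-orderability.

\begin{theorem}[{\cite[Theorem~1.1]{BRW}}]\label{brw}
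The fundamental group of a compact, connected, orientable, irreducible $3$-manifold is left-orderable if it has a nontrivial homomorphism to $\operatorname{Homeo}_+(\R)$.
\end{theorem}

\begin{theorem}[\cite{Li24}]\label{li}
A closed, orientable, irreducible $3$-manifold of Heegaard genus two with left-orderable fundamental group admits a co-oriented taut foliation.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Choose a diagram as in Lemma~\ref{diagram}. Theorem~\ref{realize} provides a closed family with slopes $s_1,\dots,s_n$. By Theorem~\ref{foliation}, it determines a co-oriented taut foliation of $M$, and by Theorem~\ref{covered} this foliation is $\R$-covered. The action of $\pi_1(M)$ on the leaf space preserves orientation and is nontrivial. A manifold with a co-oriented taut foliation is either irreducible or $S^2\times S^1$. In the first case $\pi_1(M)$ is left-orderable by Theorem~\ref{brw}, and in the second case it is $\mathbb Z$.
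\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
If $r<2g(K)-1$, the action on the leaf space above has the required property, by Theorem~\ref{covered}. The converse is Theorem~\ref{upper}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{conjecture}]
We may assume that $K$ is nontrivial. By the Main Theorem, surgeries with $r<2g(K)-1$ satisfy (b) and (c), and hence (a). So $K$ is a positive L-space knot, and all its other surgeries are L-spaces. This proves the first statement.

If $K$ has tunnel number one, its surgeries have Heegaard genus at most two. A rational homology sphere of genus at most one has finite fundamental group, and so does not satisfy (b). In genus two, Theorem~\ref{li} gives $(b)\Rightarrow(c)$. Finally, a $(1,1)$ L-space knot has tunnel number one, and either it or its mirror image is a positive braid closure \cite{Nie21}.
\end{proof}

\end{document}
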